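\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Sakhanenko's strong approximation inequalities for non-homogeneous Markov chains}

\bigskip\bigskip
{\Large Abstract}
\end{center}

We show that the partial sums $S_k$ of centered functions $X_i$ of a non-homogeneous Markov chain can be approximated by a Brownian motion $W$ as accurately as sums of independent variables. Let $1-\lambda$ be the largest maximal correlation between consecutive states and let $\sigma_k^2=\E S_k^2$. For every $p\ge2$ we construct a coupling with
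\[
\E\max_{k\le n}|S_k-W(\sigma_k^2)|^p\le K_p\,\lambda^{1-p}\sum_{i\le n}\E|X_i|^p .
\]
When $|X_i|\le C$ we construct one with error of order $(C/\lambda)\ln(2+\lambda\sigma_n/C)$, with exponential tails and absolute constants. Both bounds are optimal in order. In particular, Peligrad's central limit theorem for triangular arrays holds without its logarithmic factor, as an invariance principle with the best possible rate.

\section{Introduction and notations}

A sum of functions of a Markov chain is nearly normal when the chain forgets its past quickly compared with the size of the sum. Dobrushin \cite{Do} found the exact form of this principle for the contraction coefficient (see also \cite{SV}), and Peligrad \cite{Pe} studied it for the maximal coefficient of correlation, which covers many more chains. Here we determine how well, under this second coefficient, the whole path of partial sums can be approximated by a Brownian motion.

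Let $(\xi_i)_{1\le i\le n}$ be a Markov chain with values in arbitrary measurable spaces. Write $\rho(\xi_i,\xi_j)$ for the supremum of the correlations between square integrable functions of $\xi_i$ and of $\xi_j$. This is the norm of $g\mapsto\E(g|\xi_i)$ on the centered elements of $\LL_2(\xi_j)$, so that
\begin{equation}\label{sub}
\rho(\xi_i,\xi_k)\le\rho(\xi_i,\xi_j)\rho(\xi_j,\xi_k),\qquad i<j<k .
\end{equation}
Put
\[
\rho_m=\sup_i\rho(\xi_i,\xi_{i+m}),\qquad \lambda(i)=1-\rho(\xi_i,\xi_{i+1}),\qquad \lambda=1-\rho_1 .
\]
We consider real, centered, square integrable variables $X_i=f_i(\xi_i)$ and set
\[
S_k=\sum_{i=1}^kX_i,\qquad \sigma_k^2=\E S_k^2,\qquad \Delta_n=\max_{k\le n}|S_k-W(\sigma_k^2)| ,
\]
where $W$ is a standard Brownian motion. For a triangular array these quantities are computed in the $n$-th row, and we write $\lambda_n$ for $\lambda$.

The main theorem of \cite{Pe} states that $S_n/\sigma_n$ converges in distribution to $N(0,1)$ if the variables of the $n$-th row are bounded by $C_n$ and
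\begin{equation}\label{old}
\frac{C_n(1+|\ln\lambda_n|)}{\lambda_n\sigma_n}\to0 .
\end{equation}
For independent variables much more is true. Extending the work of Koml\'os, Major and Tusn\'ady \cite{KMT}, Sakhanenko \cite{Sa1,Sa2} constructed couplings with
\[
\E\exp(c\Delta_n/C)\le1+\sigma_n/C\ \text{ if }|X_i|\le C,\qquad\text{and}\qquad \E\Delta_n^p\le K_p\sum_{i=1}^n\E|X_i|^p .
\]
We prove the analogues of both inequalities for every Markov chain with $\lambda>0$, with the correct dependence on $\lambda$. We assume no stationarity, minorization, smoothness, or growth of the variance.

Let us describe the closest earlier results. When the individual variances are bounded above and below, Lifshits \cite[Theorem 3]{Li} had already given a Lindeberg condition with no logarithm. For uniformly bounded variables it holds when $n\lambda_n^3\to\infty$. Our contribution is therefore the sharp approximation, of which the removal of the logarithm from (\ref{old}) is one consequence. A functional central limit theorem for $\rho$-mixing arrays is proved in \cite{MPU}. Optimal rates for the single sum $S_n$ are known for bounded functions of uniformly elliptic chains \cite{DH} and of $\phi$-mixing chains \cite{HW}.

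For the path, Hafouta treated bounded functions of chains that contract uniformly in Dobrushin's sense. He obtained the almost sure error $o(\sigma_n^{1/2+\varepsilon})$ \cite{Ha1} and the Prokhorov rate $O(\sigma_n^{-1/2+\varepsilon})$ \cite{Ha2}. Our error in that situation is $O(\ln\sigma_n)$, or $O(\sigma_n^{-1}\ln\sigma_n)$ after normalization. The rates of the independent case have been reached under additional structure. Merlev\`ede and Rio \cite{MR} obtained $O(\ln n)$ for stationary geometrically ergodic chains by regeneration. Berkes, Liu and Wu \cite{BLW} obtained $o(n^{1/p})$ for stationary functions of i.i.d.\ innovations; see also \cite{KW,St}. A chain with $\rho_1<1$ need not regenerate, and need not even be absolutely regular.

The proofs use three tools.

(1) Bounds for the logarithm of the Laplace transform of a sum, in a norm that does not depend on the number of variables.

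(2) An approximate Gaussian integration by parts formula, valid after adding noise with compactly supported characteristic function.

(3) A dyadic quantile construction driven by signed densities, which is attached to the chain by a maximal coupling.

The dyadic scheme and the form of the quantile inequality come from \cite{KMT}. Integration by parts was used for strong approximation by Chatterjee \cite{Ch}. Complex perturbations of the transition operators and blocks of equal variance appear in \cite{DH}. Our choice of blocks rests on an inequality from the proof of the variance bound in \cite[Section 4]{Pe}.

Section 2 contains the results. Section 3 develops the first tool and Section 4 the other two. The results are proved in Section 5, and three analytic lemmas are proved in the Appendix.

New random variables are always defined on an extension of the probability space. We write $\Phi$ for the standard normal distribution function. The letters $K$ and $c$ denote positive constants that may change from line to line.

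\section{Results}

We begin with bounded variables. The following condition on $\tau>0$ weighs the size of the summands against the mixing available at the same times:
\begin{equation}\label{tau}
\|X_i+\dots+X_j\|_\infty\le\tau\big(1+\lambda(i)+\dots+\lambda(j-1)\big)\qquad\text{for all }i\le j .
\end{equation}
If $|X_i|\le C$ and $\lambda>0$, it holds with $\tau=C/\lambda$. It also allows many of the $\lambda(i)$ to vanish, a situation studied for the contraction coefficient in \cite{VN}.

\begin{theorem}\label{Texp}
Let $1\le n\le\infty$ and assume (\ref{tau}). There is a Brownian motion $W$ such that, for all $x\ge0$,
\begin{equation}\label{main}
\PP\Big(|S_k-W(\sigma_k^2)|>K\tau\big(x+\ln(2+\sigma_k/\tau)\big)\text{ for some }k\le n\Big)\le e^{-x},
\end{equation}
where $K$ is an absolute constant.
\end{theorem}

The first corollary contains Theorem 1 of \cite{Pe}.

\begin{corollary}\label{Carr}
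Consider a triangular array whose $n$-th row is bounded by $C_n$, and suppose that $\varepsilon_n=C_n/(\lambda_n\sigma_n)\to0$. Then the rows can be coupled with Brownian motions so that
\[
\E\Delta_n/\sigma_n\le K\varepsilon_n\ln(2+1/\varepsilon_n).
\]
In particular $S_n/\sigma_n$ converges in distribution to $N(0,1)$. Moreover, if $y_n^3\varepsilon_n\to0$, then $\PP(S_n>y\sigma_n)/(1-\Phi(y))\to1$ uniformly for $0\le y\le y_n$.
\end{corollary}

\begin{corollary}\label{Cas}
For an infinite chain with $|X_i|\le C$, $\lambda>0$ and $\sigma_k\to\infty$, there is a Brownian motion $W$ such that
\[
\limsup_{k\to\infty}\frac{|S_k-W(\sigma_k^2)|}{\ln\sigma_k}\le\frac{KC}{\lambda}\quad\text{a.s.}
\]
\end{corollary}

Our second theorem removes the boundedness. It also allows $\rho_1=1$.

\begin{theorem}\label{Tp}
Let $p\ge2$ and $n<\infty$, and suppose that $\rho_m\le1/2$ for an integer $m\ge1$. There is a Brownian motion $W$ such that
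\[
\E\Delta_n^p\le K_p\,m^{p-1}\sum_{i=1}^n\E|X_i|^p,
\]
where $K_p$ depends only on $p$. In particular, if $\lambda>0$, there is one with
\begin{equation}\label{Lp}
\E\Delta_n^p\le K_p\,\lambda^{1-p}\sum_{i=1}^n\E|X_i|^p .
\end{equation}
The same holds for centered variables of the form $X_i=f_i(\xi_{i-1},\xi_i)$.
\end{theorem}

We make no claim about the best growth of $K_p$ in $p$. The dependence on the other parameters is sharp. To see this, call \emph{lazy chain} the stationary real chain $X_i=\xi_i$ which at each step keeps its value with probability $1-\lambda$, and otherwise draws a new value from its marginal law. It has $\rho_1=1-\lambda$.

\begin{proposition}\label{Popt}
There is an absolute constant $c>0$ such that the following statements hold for every coupling of a lazy chain with a Brownian motion.

(i) If $X_i=\pm C$, $\tau=C/\lambda$ and $n\lambda\ge1/c$, then $\Delta_n\ge c\tau\ln(2+\sigma_n/\tau)$ with probability at least $1/2$.

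(ii) If $X_i=\pm C$ and $n=\lceil1/\lambda\rceil$, then $\E\Delta_n^p\ge c\lambda^{1-p}\sum_{i\le n}\E|X_i|^p$ for all $p\ge2$.

(iii) If $\lambda=1/2$ and the marginal law has unbounded support, then $\Delta_n/\ln n\to\infty$ a.s.
\end{proposition}

By (iii), and in contrast with the independent case, the logarithmic rate can fail for unbounded variables however light their tails are.

\section{Bounds for the Laplace transform of partial sums}

In this section and the next, $\xi_0$ is a constant, $0=t_0<t_1<\dots$ are integers, and
\[
\eta_j=\xi_{t_j},\qquad \G_j=\sigma(\xi_i:t_{j-1}\le i\le t_j).
\]
We fix $p\ge2$, put $\varepsilon_0=1/100$ and $r=1/300$, and assume
\[
(M_p)\qquad\qquad \rho(\eta_{j-1},\eta_j)\le20^{-p}\quad\text{for all }j\ge1 .
\]
Let $\Pi g=\E g$. By Riesz--Thorin interpolation between $\LL_2$ and $\LL_\infty$, the operator $g\mapsto\E(g|\eta_{j-1})-\E g$ has norm at most $\varepsilon_0/2$ on $\LL_s(\eta_j)$ for $2\le s\le p$. The same is true for the reversed chain. Hence, for $\G_i$-measurable $U$,
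\begin{equation}\label{cov}
\|\E(U|\G_j)-\E U\|_s\le4\cdot2^{-|i-j|}\|U\|_s,\qquad 2\le s\le p .
\end{equation}

For a power series $g=\sum_\alpha g_\alpha z^\alpha$ in finitely many variables, with random coefficients, put $[g]_s=\sum_\alpha\|g_\alpha\|_s$. These norms satisfy H\"older's inequality and are not increased by conditional expectations. For nonrandom series they all equal $\|g\|=\sum|g_\alpha|$, and the nonrandom series of finite norm form a Banach algebra $\mathcal W$.

\begin{lemma}\label{Llap}
Let $F_j$ be series with $\G_j$-measurable coefficients, no constant term, and $[F_j]_\infty\le r$. For every finite interval $I$ of indices there is $\Lambda_I=\Lambda_I(F)\in\mathcal W$, with no constant term, such that $\E\exp\sum_{j\in I}F_j=\exp\Lambda_I$. Moreover:

(a) $\|\Lambda_{I\cup J}-\Lambda_I-\Lambda_J\|\le1$ for adjacent intervals $I$ and $J$.

(b) $\|\Lambda_I-\sum_{j\in I}\E F_j\|\le K\sum_{j\in I}[F_j]_2^2$.

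(c) If $(F'_j)$ is a second such family and $F_j=F'_j$ outside an event $\Omega_j$, then
\[
\|\Lambda_I(F)-\Lambda_I(F')\|\le K_p\sum_{j\in I}\big(\PP(\Omega_j)+[F_j]_p^p+[F'_j]_p^p\big).
\]
\end{lemma}

\textbf{Proof.} Let $s\in\{2,p\}$. Suppose that $\E h=0$, $[h]_s\le1$, and that $G$ is an operator with $[(G-\Pi)g]_s\le\varepsilon_0[g]_s$. Then $G(1+h)=1+w$ with $[w]_s\le2\varepsilon_0$. With $c=1+\E w$ and $h'=c^{-1}(w-\E w)$ we get
\begin{equation}\label{cone}
G(1+h)=c(1+h'),\quad \|c-1\|\le2\varepsilon_0,\quad \E h'=0,\quad [h']_s\le\tfrac52[w]_s\le5\varepsilon_0 .
\end{equation}
Since $e^r-1\le\varepsilon_0/2$, this applies to $G_jg=\E(e^{F_j}g|\eta_{j-1})$.

Relabel so that $I=\{1,\dots,m\}$. Put $h_m=0$ and define $G_j(1+h_j)=c_j(1+h_{j-1})$ by (\ref{cone}). The Markov property gives
\begin{equation}\label{right}
\E(e^{F_{j+1}+\dots+F_m}|\eta_j)=c_{j+1}\cdots c_m(1+h_j),
\end{equation}
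so we can take $\Lambda_I=\sum\ln c_j$. At step $j$ we have $w=\E(e^{F_j}-1|\eta_{j-1})+(G_j-\Pi)h_j$. Therefore $[h_{j-1}]_s\le5[F_j]_s+[h_j]_s/2$, and
\begin{equation}\label{hsum}
\sum_j[h_j]_s^s\le10^s\sum_{j\in I}[F_j]_s^s .
\end{equation}
From $c_j-1=\E[(e^{F_j}-1)(1+h_j)]$ we obtain $\|\ln c_j-\E F_j\|\le K([F_j]_2^2+[h_j]_2^2)$, which proves (b).

The same recursion for the reversed chain gives $\E(e^{F_1+\dots+F_j}|\eta_j)=e^{\Lambda_{[1,j]}}(1+h_j^*)$, where the $h_j^*$ obey the same bounds as the $h_j$. Conditioning on $\eta_j$, we find
\[
\Lambda_{[1,m]}-\Lambda_{[1,j]}-\Lambda_{[j+1,m]}=\ln(1+\E h_j^*h_j),
\]
and (a) follows.

For (c), apply the construction to $F^t=F'+t(F-F')$, $0\le t\le1$. Conditioning the $j$-th term on $\G_j$ gives
\[
\frac{d}{dt}\Lambda_I(F^t)=\sum_{j\in I}\frac{\E[(1+h_{j-1}^*)(F_j-F_j')e^{F_j^t}(1+h_j)]}{c_j(1+\E h_{j-1}^*h_{j-1})} .
\]
The inverse of each denominator has norm at most $2$. By H\"older's inequality the norm of the numerator is at most
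\[
\PP(\Omega_j)^{1-2/p}\big(\PP(\Omega_j)^{1/p}+[h_{j-1}^*]_p\big)\big(\PP(\Omega_j)^{1/p}+[h_j]_p\big)
\le4\big(\PP(\Omega_j)+[h_{j-1}^*]_p^p+[h_j]_p^p\big).
\]
Now use (\ref{hsum}) with $s=p$ and integrate in $t$. $\Diamond$

\begin{lemma}\label{Lop}
Let $P=G_1\cdots G_m$ be a product of operators between complex $\LL_2$ spaces of probability measures, with $\|G_j-\Pi\|\le\varepsilon_0$, and let $\gamma=\E P1$. Then $\gamma\ne0$, and $\gamma>0$ if the operators are real. Moreover $\|P\|\le2|\gamma|$, and there are centered $h,h^*$ of norm at most $5\varepsilon_0$ such that
\[
P1=\gamma(1+h),\qquad \E Pg=\gamma\,\E[(1+h^*)g]\quad\text{for all }g .
\]
\end{lemma}

\textbf{Proof.} Everything except the bound on $\|P\|$ follows by iterating (\ref{cone}) for the $G_j$ and for their transposes. If $g$ is centered and $\|g\|_2\le1$, then (\ref{cone}) also gives $P(1+g)=\gamma(1+\E h^*g)(1+h')$ with $\|h'\|_2\le5\varepsilon_0$. Subtracting $P1$, we get $\|Pg\|_2\le16\varepsilon_0|\gamma|$. Hence $\|P\|\le(1+21\varepsilon_0)|\gamma|$. $\Diamond$

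\section{Gaussian approximation for sums of blocks}

\subsection{Blocks with a finite moment}

\begin{proposition}\label{PA}
Assume $(M_p)$. Let $D_j\in\LL_p(\G_j)$, $1\le j\le N$, be centered and pairwise orthogonal. There are independent centered normal variables $g_j$ with $\E g_j^2=\E D_j^2$ such that
\[
\E\max_{k\le N}\Big|\sum_{j\le k}(D_j-g_j)\Big|^p\le K_p\sum_{j\le N}\E|D_j|^p .
\]
\end{proposition}

\textbf{Proof.} Constants depend only on $p$. Put $q=2p$ and $u_m=2^{-m/p}$. For $x\in\mathbb R^N$ write $x_I=\sum_{j\in I}x_j$ and $|x|_*=\max_k|x_1+\dots+x_k|$.

\step{Step 1. A Haar basis.}
We may assume that some $D_j$ is nonzero. Let $a_j=\sum_i2^{-|i-j|}\|D_i\|_p$. Then $0<a_j\le2a_{j+1}$ and $\sum a_j^p\le3^p\sum\E|D_j|^p$. By scaling, we assume $\sum a_j^p=1$, and we have to bound the error by a constant.

For $m\ge1$, the \emph{cells of level $m$} are the level sets of $j\mapsto\lceil2^{m-1}(a_1^p+\dots+a_j^p)\rceil$. There are at most $2^{m-1}$ of them, and for large $m$ all are singletons. In such a cell the sum of the $a_j^p$, the first one excluded, is at most $2^{1-m}$. So a cell $I$ of level $m$ with at least two elements satisfies
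\begin{equation}\label{cell}
\sum_{j\in I}\E|D_j|^p\le Ku_m^p .
\end{equation}
A cell $J$ of level $m$ which is the union of two cells $J'<J''$ of level $m+1$ is called a \emph{node of level $m$}. We add one node $o$ of level $0$. There are $N$ nodes in all.

Let $v_j=\E D_j^2+\epsilon$, with $\epsilon>0$ so small that $N\sqrt\epsilon\le u_m$ whenever there is a node of level $m$. Define
\[
\phi_o(x)=\sum_jx_j,\quad w_o=\sum_jv_j,\qquad
\phi_J(x)=\frac{v_{J''}x_{J'}-v_{J'}x_{J''}}{v_J},\quad w_J=\frac{v_{J'}v_{J''}}{v_J}.
\]
If the $x_j$ are independent $N(0,v_j)$, the coefficients $\phi_J(x)$ are independent $N(0,w_J)$. In particular the coefficients determine $x$. The partial sum of $x$ at the division point of $J$ equals $\phi_J(x)$ plus a convex combination of the partial sums at the two ends of $J$. Hence
\begin{equation}\label{haar}
|x|_*\le\sum_{m\ge0}\ \max_{J\text{ of level }m}|\phi_J(x)| .
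\end{equation}

\step{Step 2. Noise.}
Fix a smooth probability density $\chi$, comparable to $(1+|x|)^{-q-2}$ from above and below, whose Fourier transform vanishes outside $[-1,1]$. To obtain one, convolve $(1+|x|)^{-q-2}$ with the square of a real Schwartz function with spectrum in $[-1/2,1/2]$, and normalize. Let $\zeta_J$ be i.i.d.\ with density $\chi$ and independent of the chain. For a node $J$ of level $m$ put
\[
D_j^{(m)}=D_j\mathbf 1(|D_j|\le u_m),\qquad H_J=\phi_J(D^{(m)}),\qquad O_J=H_J+\nu_J\zeta_J ,
\]
where $\nu_J=\nu_m>0$ is chosen below.

Order the nodes by nondecreasing level. Fix a node $J_0$, of level $m$, and let $O=(O_J)_{J\le J_0}$. This vector has the smooth positive density
\[
\mu_0(x)=\E\prod_{J\le J_0}\nu_J^{-1}\chi\big((x_J-H_J)/\nu_J\big).
\]
Let $\mathcal H$ be the Banach space of integrable functions $f$ with spectrum in $\prod_J[-1/\nu_J,1/\nu_J]$ and
\[
\|f\|_{\mathcal H}=\Big(\int|f/\mu_0|^q\mu_0\Big)^{1/q}<\infty .
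\]
A shift of $x_J$ by $h\nu_J$ changes $\mu_0$ by a factor at most $K(1+|h|)^{q+2}$, so this shift has norm at most $K(1+|h|)^{q+2}$ on $\mathcal H$. Let $\kappa$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. For $f\in\mathcal H$ we have $\nu_J\partial_Jf=\int\kappa'(h)f(\cdot-h\nu_J\mathbf e_J)\,dh$. Therefore $\partial_J$ is a bounded operator on $\mathcal H$, of norm at most $K_0/\nu_J$, where $K_0\ge1$ depends only on $p$.

We may thus substitute the commuting contractions $-\nu_J\partial_J/K_0$ for the variables $z_J$ of any series $F\in\mathcal W$. This gives an operator on $\mathcal H$ of norm at most $\|F\|$, which we denote by the same letter. It multiplies $\int e^{i\langle t,x\rangle}f(x)dx$ by the value of $F$ at $z_J=i\nu_Jt_J/K_0$.

We now set
\[
\nu_k=2K_0(k+1)^2u_k/r_1,\qquad\text{so that}\qquad \sum_{k\ge0}K_0u_k/\nu_k\le r_1 .
\]
Here $r_1\le r/2$ is an absolute constant specified after (\ref{psi1}).

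\step{Step 3. Integration by parts.}
Let $I$ be $J_0'$ or $J_0''$, or the whole index set if $J_0=o$. In each case (\ref{cell}) holds. For $J\le J_0$, the coefficient of $x_j$ in $\phi_J$ has the same value $\theta_J\in[-1,1]$ for all $j\in I$, and $\theta_J\neq0$ for at most one node of each level. Write $u=u_m$, $T=\sum_{j\in I}D_j^{(m)}$ and $V=v_I/u^2$. We claim that
\begin{equation}\label{key}
\Big\|\E(T|O)+v_I\sum_J\theta_J\,\partial_J\ln\mu_0(O)\Big\|_q\le Ku .
\end{equation}

By (\ref{cell}), $|\E T|\le Ku$. With $p'=p/(p-1)$, (\ref{cov}) and (\ref{cell}) give
\begin{align*}
|\mathrm{var}\,D_I-\mathrm{var}\,T|&=|\mathrm{cov}(D_I+T,D_I-T)|\\
&\le K\Big(\sum_{I}\E|D_j|^p\Big)^{1/p}\Big(\sum_{I}\E|D_j-D_j^{(m)}|^{p'}\Big)^{1/p'}\le Ku^2 .
\end{align*}
By orthogonality, $\mathrm{var}\,T=v_I+O(u^2)$. Let $\psi(y)=\ln\E e^{yT/u}=\sum_{k\ge1}\psi_ky^k$. We have just seen that $|\psi_1|+|2\psi_2-V|\le K$. Lemma \ref{Llap}(b) gives $\sum_{k\ge2}|\psi_k|r^k\le KV$ with an absolute constant. So, for $y\in\mathcal W$ with $\|y\|\le r/2$,
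\begin{equation}\label{psi1}
\psi'(y)=\psi_1+2\psi_2y+Vy^2\omega(y),\qquad\|\omega(y)\|\le K_1,\qquad\|\psi''(y)\|\le KV,
\end{equation}
where $K_1$ is absolute. We take $r_1=\min(r/2,1/(2K_1))$. Since $\psi(\pm r/\sqrt{1+V})\le K$, we also have
\begin{equation}\label{Tmom}
\|T/u\|_{2q}\le K\sqrt{1+V}.
\end{equation}

Introduce one more variable $z_0$, and collect the terms that involve $D_j$ to write
\[
r_1z_0T/u+\sum_{J\le J_0}K_0z_JH_J/\nu_J=\sum_{j=1}^NF_j .
\]
Then $[F_j]_\infty\le2r_1\le r$. Put $y=u\sum_J\theta_JK_0z_J/\nu_J$. We have $\|y\|\le r_1$, and as an operator $y=-u\sum_J\theta_J\partial_J$. For $j\in I$, the series $F_j$ coincides with $F_j'=(y+r_1z_0)D_j^{(m)}/u$ outside the event $\{|D_j|>u\}$, and $[F_j]_p$ and $[F'_j]_p$ are at most $\|D_j\|_p/u$. Parts (a) and (c) of Lemma \ref{Llap}, together with (\ref{cell}), yield
\begin{equation}\label{split}
\Lambda_{[1,N]}(F)=\Lambda_-+\Lambda_++\psi(y+r_1z_0)+\mathcal E,\qquad\|\mathcal E\|\le K .
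\end{equation}
Here $\Lambda_-$ and $\Lambda_+$ come from the indices on either side of $I$, and they do not contain $z_0$.

For $k=1,2$ let $\mu_k$ be the density of the measure $\E[(T/u)^k;O\in dx]$. The ratio $\mu_k/\mu_0$ is a conditional expectation, so (\ref{Tmom}) gives $\mu_k\in\mathcal H$ and $\|\mu_k\|_{\mathcal H}\le K(1+V)^{k/2}$. Differentiate $\exp\Lambda_{[1,N]}$ once and twice at $z_0=0$ and compare Fourier transforms. By (\ref{split}) and (\ref{psi1}) we obtain
\[
\mu_1=\mathcal A\mu_0,\qquad\mu_2=(\mathcal A^2+\mathcal A_2)\mu_0,\qquad \mathcal A=Vy\,(1+y\omega(y))+\mathcal B,
\]
where $\mathcal A_2,\mathcal B\in\mathcal W$ satisfy $\|\mathcal A_2\|\le K(1+V)$ and $\|\mathcal B\|\le K$. Consequently
\[
(\mathcal A-\mathcal B)^2\mu_0=\mu_2-\mathcal A_2\mu_0-2\mathcal B\mu_1+\mathcal B^2\mu_0
\]
has norm at most $K(1+V)$. The inverse of $1+y\omega(y)$ has norm at most $2$, so $V^2\|y^2\mu_0\|_{\mathcal H}\le K(1+V)$. This gives $V\|y^2\mu_0\|_{\mathcal H}\le K$ when $V\ge1$, and the same bound is trivial when $V<1$. Hence
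\[
\|\mu_1-Vy\mu_0\|_{\mathcal H}=\|V\omega(y)y^2\mu_0+\mathcal B\mu_0\|_{\mathcal H}\le K,
\]
which is (\ref{key}).

\step{Step 4. The normal variables.}
If $J_0\neq o$, the vectors $(\theta_J)$ attached to $J_0'$ and $J_0''$ differ by $1$ in the coordinate $J_0$ and agree elsewhere. We combine the two instances of (\ref{key}) with the weights $v_{J_0''}/v_{J_0}$ and $-v_{J_0'}/v_{J_0}$. If $J_0=o$ we use (\ref{key}) as it stands. Since $O_{J_0}=\E(H_{J_0}|O)+\nu_m\E(\zeta_{J_0}|O)$, in both cases
\[
\|O_{J_0}+w_{J_0}\partial_{J_0}\ln\mu_0(O)\|_q\le K\nu_m .
\]
Let $\Gamma_{J_0}$ be the quantile transform of $O_{J_0}$ to the law $N(0,w_{J_0})$, taken conditionally on $(O_J)_{J<J_0}$. Lemma \ref{Ltr} of the Appendix, applied conditionally, gives $\|O_{J_0}-\Gamma_{J_0}\|_q\le K\nu_m$, and so $\|H_{J_0}-\Gamma_{J_0}\|_q\le K\nu_m$.

We do this for every node. Each $\Gamma_J$ is independent of the earlier $O$'s, so the $\Gamma_J$ are independent. Let $\tilde g$ and $\tilde D$ be the vectors with coefficients $\Gamma_J$ and $H_J$. The $\tilde g_j$ are independent $N(0,v_j)$, and by (\ref{haar})
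\[
\big\||\tilde D-\tilde g|_*\big\|_q\le K\sum_{m\ge0}2^{m/q}(m+1)^22^{-m/p}\le K .
\]
Put $g_j=\tilde g_j(\E D_j^2/v_j)^{1/2}$. Then $\||g-\tilde g|_*\|_p\le KN\sqrt\epsilon\le K$.

\step{Step 5. The truncation.}
It remains to bound $|D-\tilde D|_*$. Let $P_m$ be the linear map that erases the coefficients of level less than $m$, and let $D^{(-1)}=D$. Comparing coefficients, we see that
\[
D-\tilde D=\sum_{m\ge0}P_m(D^{(m-1)}-D^{(m)}).
\]
If $\mathcal N$ counts the occurrences of events $\Omega_j\in\G_j$, Lemma \ref{Llap}(b) gives $\E e^{r\mathcal N}\le\exp(K\E\mathcal N)$. So, when $\E\mathcal N\le K$,
\begin{equation}\label{count}
\E\mathcal N^{pq}\le K\,\E(e^{r\mathcal N}-1)\le K\,\E\mathcal N .
\end{equation}

Let $m\ge1$. On a cell $I$ of level $m$ we have $(P_mx)_j=x_j-x_Iv_j/v_I$. Hence
\[
|P_m(D^{(m-1)}-D^{(m)})|_*\le2u_{m-1}\max_I\#\{j\in I:|D_j|>u_m\},
\]
where $I$ runs over the cells of level $m$ that are not singletons. By (\ref{cell}) and (\ref{count}), the $\LL_q$ norm of the right side is at most $K2^{m/q}u_m$, which is summable.

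The term $m=0$ is at most $2\sum_{k\ge0}2^k\mathcal N_k$, where $\mathcal N_k=\#\{j:2^k<|D_j|\le2^{k+1}\}$. The numbers $b_k=2^{kp}\E\mathcal N_k$ have sum at most $1$. We apply Jensen's inequality up to the last index $l$ with $\mathcal N_l>0$, and then H\"older's inequality and (\ref{count}):
\begin{align*}
\E\Big(\sum_k2^k\mathcal N_k\Big)^p&\le K\sum_{k\le l}2^{l(p-1)+k}\,\E[\mathcal N_k^p\mathbf 1(\mathcal N_l>0)]\\
&\le K\sum_{k\le l}2^{(k-l)/2}b_k^{1/q}b_l^{1-1/q}\le K .\qquad\Diamond
\end{align*}

\subsection{Bounded blocks}

In this subsection the chain is infinite and $Y_j=S_{t_j}-S_{t_{j-1}}$.

\begin{proposition}\label{PB}
Assume that $(M_2)$ holds, that $\sup_k\sigma_k=\infty$, that $|S_k-S_{t_{j-1}}|\le1$ for $t_{j-1}\le k\le t_j$, and that
\begin{equation}\label{B2}
\sum_{i<j\le l}\E Y_j^2\le B\big(1+\E(S_{t_l}-S_{t_i})^2\big)\qquad\text{for all }i<l .
\end{equation}
Then for every finite $n$ there is a Brownian motion satisfying (\ref{main}) with $\tau=1$ and with $K$ depending only on $B$.
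\end{proposition}

\textbf{Proof.} Constants depend only on $B$.

\step{Step 1. The variance as a clock.}
By (\ref{cov}), $|\E S_k(S_l-S_k)|\le K$ for $k\le l$, so
\begin{equation}\label{add}
\E(S_l-S_k)^2=\sigma_l^2-\sigma_k^2+O(1).
\end{equation}
For an integer $a\ge0$, let $s_a$ be the first $t_j$ with $\sigma_{t_j}^2\ge a$, and let $T_a=S_{s_a}$. By (\ref{add}), $a-K\le\sigma_k^2\le b+K$ whenever $s_a\le k\le s_b$. For an interval $I=(a,b]$ with integer ends put $T_I=T_b-T_a$ and $|I|=b-a$. Then $\E T_I^2=|I|+O(1)$, and by (\ref{B2}) the blocks that make up $T_I$ satisfy $\sum\E Y_j^2\le K|I|$.

We shall need the maximal inequality
\begin{equation}\label{osc}
\E\exp\Big(\frac r2\max_{s_a\le k\le s_b}|S_k-T_a|\Big)\le e^{K|I|}.
\end{equation}
For $s_a\le t_j\le s_b$ write $S_{t_j}-T_a=\E(T_I|\xi_0,\dots,\xi_{t_j})-A_j$, where $A_j=\E(T_b-S_{t_j}|\eta_j)$. Apply Lemma \ref{Llap} with $F_j=rzY_j$. Part (b) gives $\E e^{r|T_I|}\le e^{K|I|}$, and Doob's inequality gives a bound of the same form for the maximum of the martingale term. By Jensen's inequality and (\ref{right}), $e^{\pm rA_j}\le e^{K|I|}(1+|h_j(\pm1)|)$. So $\E\max_je^{r|A_j|}\le e^{K|I|}$ by (\ref{hsum}). The Cauchy--Schwarz inequality yields (\ref{osc}).

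\step{Step 2. Signed densities.}
From now on all intervals have length at least $\ell_0$, a large constant. Let $I=(a,b]$ and $\ell=|I|$; then $s_a<s_b$. Define operators from $\LL_2(\xi_{s_b})$ to $\LL_2(\xi_{s_a})$ by
\[
\mathcal L_I(z)g=\E(e^{zT_I}g|\xi_{s_a}),\qquad Q_I=\mathcal L_I(0).
\]
Define also $\ell\psi(z)=\ln\E e^{zT_I}+(\ell-\E T_I^2)z^2/2$ and $\mathcal R(z)=e^{-\ell\psi(z)}\mathcal L_I(z)$. By Lemmas \ref{Llap}(b) and \ref{Lop}, $\psi$ and $\mathcal R$ are analytic and bounded by $K$ for $|z|<r$. Moreover $\psi(0)=\psi'(0)=0$ and $\psi''(0)=1$. By Cauchy's estimates there is a constant $\delta\in(0,r/4)$ such that
\begin{equation}\label{an}
|\psi''(z)-1|\le\min(K|z|,1/2),\qquad\|\mathcal R(z)-Q_I\|\le K|z|,\qquad|z|\le2\delta .
\end{equation}
Fix a real even Schwartz function $\kappa$ whose Fourier transform $\hat\kappa$ equals $1$ on $[-\delta,\delta]$ and vanishes outside $[-2\delta,2\delta]$. For a Schwartz function $\phi$ put
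\begin{equation}\label{M}
M_I^\phi(y)g=\E(\phi(y-T_I)g|\xi_{s_a})=\frac1{2\pi}\int\hat\phi(t)e^{-ity}\mathcal L_I(it)g\,dt,
\end{equation}
and let $M_I=M_I^\kappa$. The next lemma is proved in the Appendix.

\begin{lemma}\label{Lloc}
(a) For $|y|\le\delta\ell/4$ we have $M_I(y)=(2\pi\ell)^{-1/2}e^{-H_I(y)}(Q_I+E_I(y))$, where $H_I$ is a real function and
\[
H_I(0)=0,\qquad|H_I'(y)-y/\ell|\le Ky^2/\ell^2,\qquad\|E_I(y)\|\le K(|y|/\ell+\ell^{-1/2}).
\]

(b) For $0<\theta\le\delta$ we have $\int_{|y|>\theta\ell}\|M_I(y)\|dy\le K_\theta e^{-\theta^2\ell/5}$.

(c) If $\hat\phi$ is supported in $\{\delta/4\le|t|\le2\delta\}$, then $\int\|M_I^\phi(y)\|dy\le K_\phi e^{-\delta^2\ell/100}$.
\end{lemma}

We take $\theta\le\delta/12$ so small, and $\ell_0$ so large, that $\|Q_I+E_I(y)-\Pi\|\le\varepsilon_0$ for $|y|\le3\theta|I|$. Lemma \ref{Lop} then applies to products of the real operators $M_I(y)$ with such arguments, after positive scalars are factored out. Step 4 imposes two more upper bounds on $\theta$, in terms of constants that do not depend on $\theta$. Let $c_0=\theta^2/6$ and $e_I=e^{-c_0|I|}$. For $\ell_0$ large, the integral in (b) is at most $e_I$, and the one in (c) is at most $K_\phi e_I$.

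Let $\cP=(I_1,\dots,I_d)$ be consecutive intervals with $\sum e_{I_j}\le1$. Call $y\in\mathbb R^d$ \emph{good} if $|y_j|\le\theta|I_j|$ for all $j$. We claim that
\begin{equation}\label{prod}
\int\|M_{I_1}(y_1)\cdots M_{I_d}(y_d)\|\,dy\le K .
\end{equation}
For good $y$ the integrand is at most $2q_\cP(y)$ by Lemma \ref{Lop}, where
\[
q_\cP(y)=\E\,M_{I_1}(y_1)\cdots M_{I_d}(y_d)1=\E\prod_j\kappa(y_j-T_{I_j}).
\]
Since $\int M_I=Q_I$, the integral of $M_I$ over $|y|\le\theta|I|$ has norm at most $1+e_I$. So the good vectors contribute at most $2\prod(1+e_{I_j})<6$. In general, fix the set $A$ of indices with $|y_j|>\theta|I_j|$, and apply this bound to each run of indices outside $A$. The total is at most $\sum_A6^{\#A+1}\prod_{j\in A}e_{I_j}\le6e^6$, which proves (\ref{prod}). Applying (\ref{prod}) on each side of $I_j$, we also get
\begin{equation}\label{bad}
\int_{|y_j|>\theta|I_j|}|q_\cP(y)|\,dy\le Ke_{I_j}.
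\end{equation}

\step{Step 3. Comparison with the true law.}
Let $\mu$ be the law of $(T_{I_1},\dots,T_{I_d})$. Let $\gamma_j$ be the law of $\zeta(\mathbf e_j-\mathbf e_{j+1})$, where $\zeta$ is $N(0,|I_j|)$, the $\mathbf e_j$ are the coordinate vectors, and $\mathbf e_{d+1}=0$. Convolution with $\gamma_j$ adds noise to the $j$-th partial sum and to no other. We claim that, in total variation norm,
\begin{equation}\label{noise}
\|(\mu-q_\cP)*\gamma_1*\dots*\gamma_d\|\le K\sum_je_{I_j}.
\end{equation}

Write $\phi_j$ for the measure with density $\phi$ on the $j$-th axis. Put $\mu_j=\mu*\kappa_j*\dots*\kappa_d$, so that $\mu_{d+1}=\mu$ and $\mu_1=q_\cP$. It suffices to bound each $(\mu_{j+1}-\mu_j)*\gamma_j$. Let $\tilde\kappa$ have Fourier transform $\hat\kappa(4t)$, and let $\mathbf 1_0$ be the unit mass at the origin. For $j<d$,
\[
(\mu_{j+1}-\mu_j)*\gamma_j=\mu_{j+2}*\big[(\kappa-\tilde\kappa)_{j+1}+\tilde\kappa_{j+1}\big]*(\mathbf 1_0-\kappa_j)*\gamma_j .
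\]
Condition on the chain up to the start of the first smoothed interval. Then (\ref{prod}) and Lemma \ref{Lloc}(c) give $\|\mu_{j+2}\|\le K$ and $\|\mu_{j+2}*(\kappa-\tilde\kappa)_{j+1}\|\le Ke_{I_{j+1}}$.

The Fourier transform of $\tilde\kappa_{j+1}*(\mathbf 1_0-\kappa_j)$ vanishes unless $|t_{j+1}|\le\delta/2$ and $|t_j|\ge\delta$, and there $\hat\kappa(4(t_j-t_{j+1}))=0$. So in the remaining term we may replace the normal density $\varphi$ that defines $\gamma_j$ by $\varphi-\varphi*\tilde\kappa$. The transform of this function is $e^{-|I_j|t^2/2}(1-\hat\kappa(4t))$. Both it and its second derivative have integral norm at most $Ke_{I_j}$, so $\int|\varphi-\varphi*\tilde\kappa|\le Ke_{I_j}$. For $j=d$ only this last argument is needed, with $t_{d+1}=0$. This proves (\ref{noise}).

\step{Step 4. The dyadic construction.}
Let $x_0\ge2\ell_0$ be a large constant, and let $N\ge x_0$ be a power of $2$ with $s_N\ge n$. Give a dyadic interval $I=(a,b]\subset(0,N]$ the \emph{weight} $|I|-(4/c_0)\ln(1+a)$. List the intervals of weight at least $x_0$ as $I^1,I^2,\dots$, by nonincreasing weight. An interval has larger weight than its halves. So we can define $\cP_0=\{(0,N]\}$, and obtain $\cP_m$ from $\cP_{m-1}$ by halving $I^m$.

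Put $\Sigma_m=\sum_{i\le m}e^{-c_0|I^i|/2}$. If $I^m$ has weight at least $x$, summing over lengths and left ends gives
\begin{equation}\label{Sig}
\Sigma_m\le K\sum_{a\ge0}(1+a)^{-2}e^{-c_0x/2}\le Ke^{-c_0x/2}.
\end{equation}
For $m\ge1$ we have $\sum_{J\in\cP_m}e_J\le2\Sigma_m$. Hence Steps 2 and 3 apply to every $\cP_m$ if $x_0$ is large. Write $q_m=q_{\cP_m}$.

Take a Brownian motion $W$, on a separate space for the moment, and write $W_I$ for its increments. If $I',I''$ are the halves of $I$, the variables $Z_o=W(N)/\sqrt N$ and $Z_I=(W_{I'}-W_{I''})/\sqrt{|I|}$ are independent and standard normal. We construct vectors $(U_J)_{J\in\cP_m}$ successively.

First, $U_{(0,N]}=\sqrt NR_o$, where $R_o$ is the quantile transform of $Z_o$ to the density proportional to $q_0(\sqrt Ns)$ on $|s|\le2\theta\sqrt N$. At step $m$ let $I=I^m$, $\ell=|I|$ and $u_I=U_I/\sqrt\ell$, and set
\[
U_{I'}=\sqrt\ell\,(u_I+R_I)/2,\qquad U_{I''}=\sqrt\ell\,(u_I-R_I)/2 .
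\]
If the vector at step $m-1$ is not good, we take $R_I=Z_I$. If it is good, we evaluate $q_m$ at the new vector with $R_I$ replaced by $s$, and restrict to $|s|\le2\theta\sqrt\ell$. The two new coordinates are then at most $3\theta\ell/2$ in modulus, so this function of $s$ is positive. We normalize it to a probability density, and let $R_I$ be the corresponding quantile transform of $Z_I$.

Put $y',y''=\sqrt\ell(u_I\pm s)/2$. By Lemmas \ref{Lop} and \ref{Lloc}(a), this density is proportional to
\[
e^{-H_{I'}(y')-H_{I''}(y'')}\,\E\big[(1+h^*)(Q_{I'}+E_{I'}(y'))(Q_{I''}+E_{I''}(y''))(1+h)\big],
\]
where $h$ and $h^*$ do not depend on $s$. The expectation lies in $[1/2,2]$. So does its value with the $E$'s omitted, and the two differ by $O((1+|u_I|+|s|)/\sqrt\ell)$. The derivative of $H_{I'}(y')+H_{I''}(y'')$ in $s$ is $s+O((u_I^2+s^2)/\sqrt\ell)$. The density is therefore proportional to $e^{-s^2/2+g(s)}$, with
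\[
|g(s)|\le K_2\ell^{-1/2}(1+|s|)(1+u_I^2+s^2).
\]
The same holds for $R_o$, with $\ell=N$ and $u_I$ replaced by $0$.

We apply Lemma \ref{Lq} of the Appendix with $\alpha=K_2/\sqrt\ell$, $\beta=\alpha(1+u_I^2)$ and $b=2\theta\sqrt\ell$. Its hypotheses hold if $\theta\le1/(200K_2)$ and $\ell_0$ is large. If the vector at step $m$ is good, then all the earlier ones are good, and $|R_I|\le b/2$. In that case, for $I=I^1,\dots,I^m$,
\begin{equation}\label{qi}
|R_I-Z_I|\le K_3\frac{1+u_I^2+R_I^2}{\sqrt{|I|}},\qquad|R_o-Z_o|\le K_3\frac{1+R_o^2}{\sqrt N}.
\end{equation}
The constants $K_2$ and $K_3$ do not depend on $\theta$. We require $\theta\le1/(30K_3)$ and $\ell_0\ge K_3^2$.

\step{Step 5. Attaching the chain.}
Let $\nu_m$ be the law of $(U_J)_{J\in\cP_m}$, and let $\mathcal K_m$ be the Markov kernel of step $m$. Let $\bar q_m\ge0$ be the restriction of $q_m$ to good vectors. Let $q^*\ge0$ be its restriction to the vectors that arise from a good vector of step $m-1$ and some $|s|\le2\theta\sqrt\ell$. Let $\mathsf p$ be the map that adds the two new coordinates. By construction, $q^*=(\mathsf pq^*)\mathcal K_m$.

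The density $\mathsf pq_m$ is obtained from $q_{m-1}$ by replacing $M_I$ with $M_I^{\kappa*\kappa}$. So Lemma \ref{Lloc}(c) and (\ref{prod}) give $\|\mathsf pq_m-q_{m-1}\|\le Ke_I$. Above the good vectors of step $m-1$, the densities $q_m$, $q^*$ and $\bar q_m$ differ only where one of the two new coordinates exceeds $\theta\ell/2$ in modulus. By (\ref{bad}),
\[
\|\bar q_{m-1}\mathcal K_m-\bar q_m\|\le\|\bar q_{m-1}-\mathsf pq^*\|+\|q^*-\bar q_m\|\le Ke^{-c_0\ell/2}.
\]
Also $\|\nu_0-\bar q_0\|\le Ke^{-c_0N}$, by (\ref{bad}) and $\int q_0=1$. Markov kernels contract total variation. Summing these bounds and using (\ref{bad}) once more, we get for $m\ge1$
\begin{equation}\label{tv}
\|\nu_m-\bar q_m\|+\|\nu_m-q_m\|\le K\Sigma_m .
\end{equation}

For a division point $b$ of $\cP_m$, let $U_b$ be the sum of the $U_J$ to its left. This does not depend on $m$. Let $\zeta_b$ and $\zeta_b'$ be further independent Brownian motions, and put
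\[
O_m=\big(T_b+\zeta_b(b-a)\big)_{(a,b]\in\cP_m},\qquad O_m'=\big(U_b+\zeta_b'(b-a)\big)_{(a,b]\in\cP_m}.
\]
By (\ref{noise}) and (\ref{tv}), their laws are within $K\Sigma_m$ in total variation. In both sequences one passes from index $m$ to $m-1$ by the same rule: delete one coordinate and add a fresh normal variable to another. So the same bound holds for the laws of $(O_i)_{i\le m}$ and $(O'_i)_{i\le m}$.

Goldstein's maximal coupling theorem \cite{Go} states that two random sequences in a Polish space can be coupled so that, for all $k$ at once, the probability that they disagree at some index $\ge k$ equals the total variation distance between the laws of their tails from $k$ on. We apply it to our finite sequences read backwards, and adjoin the remaining variables through their conditional laws. This places $W$ and the chain on one space. Let $\Omega_m$ be the event that $O_m=O_m'$ and that the vector at step $m$ is good. Then, by (\ref{tv}),
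\begin{equation}\label{Om}
\PP(\Omega_m)\ge1-K\Sigma_m\qquad\text{for every }m\ge1 .
\end{equation}

\step{Step 6. The error.}
Let $0<a<N$ be a division point of $\cP_m$. Let $J_0\supset J_1\supset\dots$ be the dyadic intervals that have $a$ in their interior. All of them occur among $I^1,\dots,I^m$. Write $u_i,R_i,Z_i$ for the variables attached to $J_i$, so that $u_0=R_o$ and $u_{i+1}=(u_i\pm R_i)/\sqrt2$. Put $\omega_i=\min(1,a/|J_i|)^{1/2}$. Then $\sum\omega_i\le K\ln(2+a)$. Successive linear interpolation gives
\[
U_a-W(a)=\frac a{\sqrt N}(R_o-Z_o)+\sum_i\frac{\mathrm{dist}(a,\partial J_i)}{\sqrt{|J_i|}}(R_i-Z_i).
\]
On $\Omega_m$, (\ref{qi}) bounds the modulus of this by $K\sum\omega_i(1+u_i^2+R_i^2)$.

Let $|v|_\omega^2=\sum\omega_iv_i^2$. Since $\omega_{i+1}\le\sqrt2\,\omega_i$, the recursion for $u_i$ gives $|u|_\omega\le\sqrt{\omega_0}|R_o|+2^{-1/4}(|u|_\omega+|R|_\omega)$. Thus $|u|_\omega\le7(\sqrt{\omega_0}|R_o|+|R|_\omega)$. On $\Omega_m$ we have $|u_i|,|R_i|\le\theta\sqrt{|J_i|}$, so (\ref{qi}) gives
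\[
|R_i|\le|Z_i|+1+(|u_i|+|R_i|)/30,\qquad|R_o|\le|Z_o|+1+|R_o|/30 .
\]
Combining these inequalities, we find that on $\Omega_m$
\[
|U_a-W(a)|\le K\Theta_a,\qquad\text{where }\Theta_a=\omega_0Z_o^2+\sum_i\omega_i(1+Z_i^2).
\]
By independence, $\E e^{\Theta_a/4}\le(2+a)^K$.

Now fix $x\ge x_0$, and let $m$ be the number of dyadic intervals of weight at least $x$. Every $J=(a,b]\in\cP_m$ satisfies $|J|<x+(4/c_0)\ln(1+a)$. Let $J^-$ be the interval of $\cP_m$ that precedes $J$. For $s_a\le k\le s_b$ we have, on $\Omega_m$,
\[
|S_k-W(\sigma_k^2)|\le|S_k-T_a|+|W(\sigma_k^2)-W(a)|+\big|(\zeta_a-\zeta_a')(|J^-|)\big|+K\Theta_a .
\]
For $a=0$ the last two terms are absent and $\Omega_m$ is not needed; this covers the case $m=0$.

Let $\Xi$ be the maximum over $s_a\le k\le s_b$ of any one of the four terms. By Step 1, the reflection principle and the bound for $\Theta_a$,
\[
\E e^{c\Xi}\le\exp\big(K(x+\ln(2+a))\big).
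\]
So $\Xi>K'(x+\ln(2+a))$ has probability at most $e^{-x}(2+a)^{-2}$, for a suitable constant $K'$. We sum over $a$ and use (\ref{Om}), (\ref{Sig}) and $a\le\sigma_k^2+K$. Outside an event of probability $Ke^{-cx}$,
\[
|S_k-W(\sigma_k^2)|\le K\big(x+\ln(2+\sigma_k)\big)\qquad\text{for all }k\le n .
\]
The coupling does not depend on $x$, and an affine change of $x$ gives (\ref{main}). $\Diamond$

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{Texp}}

Suppose first that $n$ is finite, and scale so that $\tau=1/17$. Continue the chain by independent symmetric variables $X_i=\xi_i=\pm\tau$ for $i>n$. Then $\lambda(i)=1$ for $i\ge n$, condition (\ref{tau}) still holds, and $\sigma_k\to\infty$.

Let $A_k=\sum_{i>k}\E(X_i|\xi_k)$, which is a finite sum. The variables $d_k=X_k+A_k-A_{k-1}$ are martingale differences, and $A_k=\E(X_{k+1}+A_{k+1}|\xi_k)$. Since $X_{k+1}+A_{k+1}$ is a centered function of $\xi_{k+1}$, we have, as in \cite[Section 4]{Pe},
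\begin{equation}\label{pel}
\E d_{k+1}^2=\E(X_{k+1}+A_{k+1})^2-\E A_k^2\ge\lambda(k)\,\E(X_{k+1}+A_{k+1})^2\ge\lambda(k)\,\E A_k^2 .
\end{equation}

Divide the positive integers into consecutive windows $\mathcal I_1,\mathcal I_2,\dots$, on each of which the sum of the $\lambda(k)$ lies in $[1,2)$. For $j\ge1$ let $t_j$ minimize $\E A_k^2$ over $k\in\mathcal I_{7j}$. Six whole windows separate consecutive $t_j$. So (\ref{sub}) gives $\rho(\eta_{j-1},\eta_j)\le e^{-6}<1/400$, which is $(M_2)$. A block meets at most eight windows, so $|S_k-S_{t_{j-1}}|\le17\tau=1$ on it. By (\ref{cov}), $\|A_{t_j}\|_2\le4$. By (\ref{pel}) and the choice of $t_j$,
\[
\E A_{t_j}^2\le\sum_{k\in\mathcal I_{7j}}\E d_{k+1}^2 .
\]
Write $Y_j=\sum_{t_{j-1}<k\le t_j}d_k+A_{t_{j-1}}-A_{t_j}$. We use the last bound for $i<j<l$, and $\|A_{t_j}\|_2\le4$ for $j=i,l$. This gives
\[
\sum_{i<j\le l}\E Y_j^2\le9\sum_{t_i<k\le t_l}\E d_k^2+K=9\,\E(S_{t_l}-S_{t_i}+A_{t_l}-A_{t_i})^2+K .
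\]
So (\ref{B2}) holds with an absolute constant, and Proposition \ref{PB} applies.

Now let $n=\infty$. For each finite horizon we have obtained a law of $((X_i)_{i\ge1},W)$ on $\mathbb R^{\mathbb N}\times C[0,\infty)$. These laws have the same marginals, so a subsequence converges weakly. For a fixed $x$ and a fixed finite horizon the event in (\ref{main}) is open, so its probability under the limit law is at most $e^{-x}$. It remains to let the horizon increase. $\Diamond$

\subsection{Proof of Corollaries \ref{Carr} and \ref{Cas}}

Take $\tau=C_n/\lambda_n=\varepsilon_n\sigma_n$. By (\ref{add}), $\sigma_k^2\le\sigma_n^2+K\tau^2$ for $k\le n$. Hence
\[
\PP\big(\Delta_n/\sigma_n>K\varepsilon_n(x+\ln(2+1/\varepsilon_n))\big)\le e^{-x},
\]
and integration gives the bound on $\E\Delta_n$. Next take $x=y^2+\ln(1/\varepsilon_n)$, and put $d=K\varepsilon_n(x+\ln(2+1/\varepsilon_n))$. Then
\[
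1-\Phi(y+d)-\varepsilon_ne^{-y^2}\le\PP(S_n>y\sigma_n)\le1-\Phi(y-d)+\varepsilon_ne^{-y^2}.
\]
Since $d(1+y)\to0$ uniformly for $0\le y\le y_n$, both bounds are equivalent to $1-\Phi(y)$. Corollary \ref{Cas} follows from (\ref{main}) with $n=\infty$ by letting $x\to\infty$. $\Diamond$

\subsection{Proof of Theorem \ref{Tp}}

We may assume that $L=m^{p-1}\sum\E|X_i|^p$ is finite. Continue the chain by constants, with $X_i=0$ for $i>n$, and put $t_j=jm\lceil5p\rceil$. Then $(M_p)$ holds by (\ref{sub}). Let $Y_j$ and $Y_j^*$ be the sums of $X_k$ and of $|X_k|$ over $t_{j-1}<k\le t_j$. They are $\G_j$-measurable, also when $X_k=f_k(\xi_{k-1},\xi_k)$. The numbers $\beta_j=\sum_i2^{-|i-j|}\|Y_i^*\|_p$ satisfy $\sum\beta_j^p\le K_pL$, by the inequalities of Young and H\"older.

Let $A_j=\sum_{i>j}\E(Y_i|\eta_j)$ and $D_j=Y_j+A_j-A_{j-1}$. Then $A_0=0$, and $\|A_j\|_p\le4\beta_j$ by (\ref{cov}). The $D_j$ are $\G_j$-measurable martingale differences with $\sum\E|D_j|^p\le K_pL$. Put $M_j=D_1+\dots+D_j$ and $V_j=\E M_j^2$. Proposition \ref{PA} provides a Brownian motion with
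\[
\E\max_j|M_j-W(V_j)|^p\le K_pL .
\]

For $t_{j-1}<k\le t_j$, the variable $R_k=M_j-S_k=S_{t_j}-S_k+A_j$ is $\G_j$-measurable, and $|R_k|\le Y_j^*+|A_j|$. By (\ref{cov}),
\[
|V_j-\sigma_k^2|=|2\E S_kR_k+\E R_k^2|\le K\beta_j^2 .
\]
So the maximum of $|R_k|+|W(\sigma_k^2)-W(V_j)|$ over the $j$-th block has $p$-th moment at most $K_p\beta_j^p$. Summing over $j$ proves the first assertion. For (\ref{Lp}) take $m=\lceil1/\lambda\rceil\le2/\lambda$, for which $\rho_m\le e^{-1}$. $\Diamond$

\subsection{Proof of Proposition \ref{Popt}}

For a lazy chain, $\E X_iX_j=(1-\lambda)^{|i-j|}\E X_1^2$. When $X_i=\pm C$ and $m\ge1/\lambda$, it follows that
\[
\sigma_{k+m}^2-\sigma_k^2\ge\sigma_m^2\ge C^2m\sum_{0\le d<m/2}(1-\lambda)^d\ge\frac{C^2m}{3\lambda}.
\]
So $|W(\sigma_{k+m}^2)-W(\sigma_k^2)|>2Cm$ has probability at least $1-\Phi(\sqrt{12\lambda m})\ge ce^{-7\lambda m}$. As $|S_{k+m}-S_k|\le Cm$, this event forces $\Delta_n\ge Cm/2$ when $k+m\le n$. Taking $k=0$ and $m=n$ proves (ii).

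For (i) take $m=\lceil\ln(n\lambda)/(14\lambda)\rceil$. Disjoint stretches give $\lfloor n/m\rfloor\ge cn\lambda/\ln(n\lambda)$ independent events of this kind, each of probability at least $c(n\lambda)^{-1/2}$. For large $n\lambda$ one of them occurs with probability at least $1/2$. Since $(\sigma_n/\tau)^2\le2n\lambda$, (i) follows.

For (iii) fix $A>0$, and let $m=\lfloor\frac12\log_2n\rfloor$. Given the past, a stretch of $m$ steps consists of one repeated value of modulus greater than $A$ with probability at least $n^{-1/2}\PP(|X_1|>A)$. By the Borel--Cantelli lemma, almost surely for all large $n$ this happens in one of the first $\lfloor n/m\rfloor$ disjoint stretches. The corresponding increments of $W$ have variance at most $3m\E X_1^2$. So, almost surely for all large $n$, they are all at most $K\ln n$ in modulus, where $K$ does not depend on $A$. Thus $2\Delta_n\ge Am-K\ln n$ for large $n$, and $A$ is arbitrary. $\Diamond$

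\section{Appendix}

The first lemma is a transport--information inequality of a known type; see \cite{OV} for $q=2$. We give a direct proof.

\begin{lemma}\label{Ltr}
Let $X$ be integrable, with a positive $C^1$ density $f$ and distribution function $F$. Let $w>0$, $q\ge2$ and $\Gamma(x)=\sqrt w\,\Phi^{-1}(F(x))$. Then
\[
\|X-\Gamma(X)\|_q\le\|X+wf'(X)/f(X)\|_q .
\]
\end{lemma}

\textbf{Proof.} Put $D=x-\Gamma$ and $R=x+wf'/f$, and assume $\|R(X)\|_q<\infty$. If $\gamma$ is the $N(0,w)$ density, then $f=\gamma(\Gamma)\Gamma'$. So $h=f-\gamma(\Gamma)$ satisfies $h=-\gamma(\Gamma)D'$ and $wh'=(R-D)f$, and $h$ tends to $0$ along sequences going to $\pm\infty$. For a bounded, odd, nondecreasing $C^1$ function $\phi$, integration by parts gives
\[
\int(R-D)\phi(D)f=w\int\gamma(\Gamma)\phi'(D)(D')^2\ge0 .
\]
If $|\phi(y)|\le|y|^{q-1}$, H\"older's inequality yields $\int D\phi(D)f\le\|R(X)\|_q(\int D\phi(D)f)^{1-1/q}$. Now let $|\phi(y)|$ increase to $|y|^{q-1}$. $\Diamond$

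\begin{lemma}\label{Lq}
Let $b\ge1$, $e^{-b^2/8}\le\alpha\le\beta$ and $\alpha b\le1/100$. Let $F$ be the distribution function of a density proportional to $e^{-s^2/2+g(s)}$ on $[-b,b]$, where $|g(s)|\le(1+|s|)(\beta+\alpha s^2)$. Then, with an absolute constant $K$,
\[
|\Phi^{-1}(F(x))-x|\le K(\beta+\alpha x^2)\qquad\text{for }|x|\le b/2 .
\]
\end{lemma}

\textbf{Proof.} By reflection we may assume $x\ge0$. Put $\Psi=1-\Phi$ and $\omega=\beta+\alpha x^2$. Let $Z$ be standard normal, and let $t$ have the law of $Z-x$ given $Z>x$. Then $t$ is stochastically smaller than $|Z|$, so the event $A=\{t\le b-x\}$ has probability at least $1-\alpha$. On $A$,
\[
|g(x+t)|\le2\omega(1+x+t)+v,\qquad\text{where }v=2\alpha(1+x+t)t^2\le t^2/25 .
\]
We have $\E e^{4\omega t}\le e^{K\omega(1+\omega)}$, and $\E e^{2v}\mathbf 1_A\le1+\E\,2ve^{2t^2/25}\le1+K\alpha(1+x)$. Using the Cauchy--Schwarz inequality for the upper bound and Jensen's inequality on $A$ for the lower bound, we get
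\[
\int_x^be^{g}\,d\Phi=\Psi(x)\,\E e^{g(x+t)}\mathbf 1_A=\Psi(x)\exp\big(O(\omega(1+x+\omega))\big).
\]
The case $x=0$ and its reflection show that $\int_{-b}^be^gd\Phi=\exp(O(\beta(1+\beta)))$. Hence $z=\Phi^{-1}(F(x))$ satisfies
\[
|\ln\Psi(z)-\ln\Psi(x)|\le K\omega(1+x+\omega).
\]
This remains true with $z^+=\max(z,0)$ in place of $z$. Since $-(\ln\Psi)'(s)\ge c(1+s)$ for $s\ge0$, the left side is then at least $cd(1+x+d)$, where $d=|z^+-x|$. So $d\le K\omega$. Finally, this bound applied to the reflected density at $x=0$ gives $z\ge\Phi^{-1}(F(0))\ge-K\beta$, whence $z^+-z\le K\beta$. $\Diamond$

\bigskip

\textbf{Proof of Lemma \ref{Lloc}.} For $z=s+it$ with $|z|\le2\delta$, (\ref{an}) and Cauchy's estimates give
\[
\mathrm{Re}\,\psi(z)\le\psi(s)-t^2/4,\qquad s^2/4\le\psi(s)\le3s^2/4,\qquad\|\mathcal L_I^{(k)}(z)\|\le K\ell^k|e^{\ell\psi(z)}|\quad(k\le2).
\]

(c) We use (\ref{M}) directly, and also after two integrations by parts. This gives $(1+y^2)\|M_I^\phi(y)\|\le K_\phi\ell^2e^{-\delta^2\ell/64}$, which suffices.

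(b) Integrate by parts twice in (\ref{M}). The range $\delta\le|t|\le2\delta$ contributes $O(\ell^2e^{-\delta^2\ell/4})$ to $y^2M_I(y)$. The rest is a constant times the integral of $e^{-zy}\mathcal L_I''(z)$ over $[-i\delta,i\delta]$. Replace this segment by the other three sides of the rectangle with vertices $\pm i\delta$ and $h\pm i\delta$, where $h=\theta\,\mathrm{sgn}\,y$. If $|y|>\theta\ell$, then on these sides $sy\ge\ell s^2$, and so
\[
\mathrm{Re}(\ell\psi(z)-zy)\le-\ell|z|^2/4\le-\ell\theta^2/4 .
\]
Thus $\|M_I(y)\|\le K\ell^2y^{-2}e^{-\ell\theta^2/4}$, and (b) follows.

(a) Let $h$ be the real solution of $\psi'(h)=y/\ell$. Then $|h|\le2|y|/\ell\le\delta/2$. Put $H_I(y)=hy-\ell\psi(h)$. We have $H_I'(y)=h=y/\ell+O(y^2/\ell^2)$ and $0\le H_I(y)\le y^2/\ell\le\delta^2\ell/16$.

In (\ref{M}), deform $[-i\delta,i\delta]$ as before, with this $h$. By convexity, $\ell\psi(s)-sy\le0$ for $s$ between $0$ and $h$. So the horizontal sides and the range $\delta\le|t|\le2\delta$ contribute $O(e^{-\delta^2\ell/4})=e^{-H_I(y)}O(1/\ell)$. The vertical side contributes
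\[
\frac{e^{-H_I(y)}}{2\pi}\int_{-\delta}^{\delta}e^{\ell[\psi(h+it)-\psi(h)-it\psi'(h)]}\,\mathcal R(h+it)\,dt .
\]
The exponent equals $-\ell t^2/2+O(\ell t^2(|h|+|t|))$, and its real part is at most $-\ell t^2/4$. By (\ref{an}), the integrand differs from $e^{-\ell t^2/2}Q_I$ by at most $Ke^{-\ell t^2/4}(1+\ell t^2)(|h|+|t|)$ in norm. The integral is therefore $(2\pi/\ell)^{1/2}(Q_I+O(|h|+\ell^{-1/2}))$, which proves (a). $\Diamond$

\end{document}
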